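\documentclass[reqno,oneside]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newcommand{\stirling}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}
\newcommand{\stirlingsec}[2]{\genfrac{\{}{\}}{0pt}{}{#1}{#2}}
\newcommand{\R}{\mathbb R}\newcommand{\N}{\mathbb N}\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}\newcommand{\Sp}{\mathbb S}\newcommand{\F}{\mathcal F}
\newcommand{\eps}{\varepsilon}\newcommand{\bj}{\mathbf j}\newcommand{\dd}{\mathrm d}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\conv}{conv}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title[Face numbers of convex hulls of random walks]{Face numbers of convex hulls of random walks: splitting tessellations and non-Gaussian fluctuations}
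\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $C_{n,d}$ be the convex hull of a Gaussian random walk with $n$ steps in $\R^d$. Its expected number of $k$-dimensional faces is known exactly and grows like $(\log n)^{d-1}$. We determine the fluctuations of this number for every $k$ and every fixed $d\geq 2$. They are Gaussian of order $\sqrt{\log n}$ in the plane, and Gaussian of order $\log n\,\sqrt{\log\log n}$ in dimension three. For $d\geq4$ they have order $(\log n)^{d-2}$ and the central limit theorem fails: all face numbers follow one non-Gaussian functional of the limiting Brownian motion. The three regimes are explained by a local limit theorem: magnified by the factor $\log n$, the normal fan of $C_{n,d}$ converges to the STIT tessellation of Nagel and Weiss.
\end{abstract}

\keywords{Random walks, convex hulls, $f$-vectors, normal fan, STIT tessellation, central limit theorem, non-Gaussian limit, conic intrinsic volumes, Stirling numbers}
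\subjclass[2020]{Primary: 60D05, 60F05; Secondary: 52A22, 60G50, 60J65}
\maketitle
\tableofcontents

\section{Introduction and summary of main results}

\subsection{Introduction}
This paper determines the limit laws of the face numbers of the convex hull of a Gaussian random walk. Fix $d\geq 2$, let $B$ be a standard Brownian motion in $\R^d$, and put
$$
C_{n,d}:=\conv\{B(i/n): 0\leq i\leq n\}.
$$
Up to a dilation, this is the hull of a walk with $n$ standard Gaussian steps. Let $f_k(C_{n,d})$ be its number of $k$-dimensional faces, $0\le k\le d-1$.

The mean is completely understood. Baxter~\cite{Ba} computed it in the plane, and facets were treated in~\cite{BB,VZ}. Kabluchko, Vysotsky and Zaporozhets~\cite{KVZ} proved, for a large class of step distributions, that
\begin{equation}\label{eq:mean}
\E f_k(C_{n,d})=\frac{2\,k!}{n!}\sum_{l\geq0}\stirling{n+1}{d-2l}\stirlingsec{d-2l}{k+1}\sim c_{k,d}(\log n)^{d-1},
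\qquad c_{k,d}:=\frac{2\,k!}{(d-1)!}\stirlingsec{d}{k+1},
\end{equation}
where the brackets denote Stirling numbers of the first and second kind. Kabluchko and Marynych~\cite{KM} expressed~\eqref{eq:mean} through the Lah distribution and derived neighborliness thresholds in growing dimension.

These results rest on combinatorial identities that yield first moments only. For hulls of \emph{independent} points, the face numbers satisfy a central limit theorem in every dimension~\cite{Re,BV}. For walks there are limit theorems for the perimeter and the area~\cite{WX}, but we know of no limit law for the face numbers, even in the plane. It turns out that the analogy with independent points breaks down in dimension four.

\subsection{Main results}
Define the normalized fluctuation
$$
\Theta_{n,k}:=\frac{f_k(C_{n,d})-c_{k,d}(\log n)^{d-1}}{(d-1)\,c_{k,d}\,(\log n)^{d-2}}.
$$
For a two-dimensional linear subspace $L$, project $B([0,1])$ onto $L$. Let $\mathsf N_\eps(L)$ count the edges of the convex hull of the projection whose endpoints are visited at least $\eps$ apart in time. Put $\Gamma_\eps:=\frac12\int \mathsf N_\eps(L)\,\dd L$, where $\dd L$ is the invariant probability measure.

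\begin{theorem}[Fluctuations of the face numbers]\label{thm:main}
Fix $d\geq2$ and $k\in\{0,\ldots,d-1\}$, and let $n\to\infty$.
\begin{itemize}
\item[(a)] If $d=2$, then $\Theta_{n,k}/\sqrt{\frac12\log n}$ converges in distribution to ${\rm N}(0,1)$.
\item[(b)] If $d=3$, then $\Theta_{n,k}/\sqrt{\log\log n}$ converges in distribution to ${\rm N}(0,1)$.
\item[(c)] If $d\geq4$, then $\Theta_{n,k}$ converges in probability to
$$
M_d:=\gamma_{\rm E}+\lim_{\eps\downarrow0}\big(\Gamma_\eps-\log(1/\eps)\big),
$$
where $\gamma_{\rm E}$ is Euler's constant and the limit exists in probability. We have $\E M_d^2<\infty$, but $\E e^{-zM_d}=\infty$ for all large $z$. In particular, $M_d$ is neither constant nor Gaussian.
\end{itemize}
\end{theorem}

For example, the number of vertices is approximately ${\rm N}(2\log n,\,2\log n)$ in the plane, and approximately ${\rm N}(\log^2n,\,4\log^2n\,\log\log n)$ in $\R^3$. The limit in (c) does not depend on $k$.

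The second result describes the geometry behind this. Let $\Lambda$ be the motion-invariant measure on hyperplanes of $\R^{d-1}$ that gives mass $r/\pi$ to those hitting a segment of length $r$. In the \emph{STIT process} $(\mathcal Y_s)_{s>0}$ of Nagel and Weiss~\cite{NW}, every cell of a tessellation is independently cut in two by a hyperplane $H$ at rate $\Lambda(\dd H)$. On a finite set of points it induces a Markov chain of partitions, started from the trivial one, in which each block is split by $H$ at rate $\Lambda(\dd H)$. For $d=2$ the cut points form a Poisson process of intensity $s/\pi$.

\begin{theorem}[Local limit of the normal fan]\label{thm:fan}
Let $e$ be a unit vector. Let $u_1,\ldots,u_r$ be unit vectors, depending on $n$, such that $(u_i-e)\log n\to x_i$ for distinct $x_1,\ldots,x_r\in e^\perp\cong\R^{d-1}$. Partition $\{1,\ldots,r\}$ according to the vertex of $C_{n,d}$ that maximizes $\ip{u_i}{\cdot}$. This partition converges in distribution to the partition of $x_1,\ldots,x_r$ by the cells of $\mathcal Y_1$.
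\end{theorem}

\subsection{Summary of the proofs}
The clock of the STIT process is the logarithm of the time resolution at which the walk is observed. The argument has the following steps.
\begin{itemize}
\item[(a)] A face is obtained by inserting excursions at a maximum of the walk (Section~\ref{sec:insert}). This is a Palm version of the cyclic shift argument of~\cite{Ba,BB,VZ}.
\item[(b)] We bound all moments of the number of faces with normals in a small cap (Section~\ref{sec:moments}).
\item[(c)] Given a coarse skeleton of the walk, fine faces appear at an almost deterministic rate, and distant caps are almost independent (Section~\ref{sec:skeleton}).
\item[(d)] The fluctuations of every $f_k$ reduce to those of the sum of the external angles at the edges (Section~\ref{sec:reduction}).
\item[(e)] We prove the local limit theorem in Section~\ref{sec:local} and analyze the angle sum in Sections~\ref{sec:clt} and~\ref{sec:high}.
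\end{itemize}
For the STIT process itself, Schreiber and Th\"ale~\cite{ST} showed that the total surface content is asymptotically Gaussian, with a logarithmic correction, in the plane, and is not Gaussian in higher dimensions. Their martingale method, and their idea of excluding normality by a tail estimate, are the models for Sections~\ref{sec:clt} and~\ref{sec:high}. Theorem~\ref{thm:main} does not follow from their results and Theorem~\ref{thm:fan}, because the fluctuations are of lower order than anything a local limit controls. Our proofs use the Gaussian step distribution, and we make no claim about other steps or growing $d$.

\section{Faces as inserted excursions}\label{sec:insert}

\subsection{Notation}
Put $t:=\log n$ and $q:=1-1/n$. It is convenient to stop the walk at an independent time $G$ with $\P[G\geq g]=q^g$. Let $T:=G/n$, let $S_i:=B(i/n)$ for $0\le i\le G$, and let $\mathsf C$ be the convex hull of these points. Lemma~\ref{lem:derandom} will take us back to $C_{n,d}$. Constants $C,c>0$ depend only on $d$ and on parameters declared fixed, and $\|\cdot\|_p$ is the $L^p$-norm. The unit sphere is $\Sp$, with uniform probability measure $\sigma$. A cap of radius $\rho$ is a set $\{u\in\Sp:|u-e|\le\rho\}$.

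Let $0\le l\le d-1$. An $l$-face $F$ has vertices $S_{i_0},\ldots,S_{i_l}$ with $i_0<\dots<i_l$. Its \emph{gaps} are $j_r=i_r-i_{r-1}$ and its \emph{sides} are $v_r=S_{i_r}-S_{i_{r-1}}$. We write $\hat v_r=v_r\sqrt{n/j_r}$. Let $\gamma_F$ be the uniform probability measure on $\Sp\cap\{v_1,\ldots,v_l\}^\perp$, restricted to the outer normals of $F$. Its mass is the external angle at $F$.

The \emph{level} of a gap $j$ is $\log(n/j)\le t$. For $1\le s\le t$ let $\mu_l^s$ be the sum of $\gamma_F$ over the $l$-faces all of whose gaps have level at most $s$. Thus $\mu_0^s=\sigma$. Put
$$
h(s):=\sum_{j\geq ne^{-s}}\frac{q^j}j=s+O(1),\qquad W^s:=\mu_1^s(\Sp)-h(s),\qquad W:=W^t,
$$
and note that $h(t)=t$.

For a plane $L$, let $N_L^s(A)$ count the edges of the projection of $\mathsf C$ onto $L$ that have level at most $s$ and outer normal in $A\subset\Sp$. A random plane meets $v^\perp$ in a uniformly distributed line. This gives the Crofton formula
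\begin{equation}\label{eq:crofton}
\mu_1^s(A)=\frac12\int N_L^s(A)\,\dd L .
\end{equation}

\subsection{The insertion formula}
Fix $\bj=(j_1,\ldots,j_l)$ and put $\pi_\bj:=\prod_r q^{j_r}/j_r$. Take independent walks with $j_1,\ldots,j_l$ steps, called \emph{excursions}, with displacements $v_1,\ldots,v_l$. Let $u$ be uniform on $\Sp\cap\{v_1,\ldots,v_l\}^\perp$. Shift the steps of each excursion cyclically so that it stays in $\{\ip u\cdot\le0\}$. Insert the excursions, in order, into an independent copy of $S$ at the time at which $\ip u{S}$ is maximal. Call the resulting walk $S^+$ and the new face $F^+$.

\begin{lemma}[Insertion formula]\label{lem:insert}
For every measurable $\Phi\geq0$,
$$
\E\sum_{F\text{ with gaps }\bj}\int\Phi(u,S,F)\,\gamma_F(\dd u)=\pi_\bj\,\E\,\Phi(u,S^+,F^+).
$$
For a walk with exactly $n$ steps the same holds with $q=1$, the excursions being inserted into a walk with $n-\sum j_r$ steps.
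\end{lemma}
\begin{proof}
Let $u$ be orthogonal to all sides of a tuple $(i_0,\ldots,i_l)$. It is an outer normal exactly when two conditions hold. First, each stretch between consecutive indices stays in $\{\ip u\cdot\le0\}$, relative to its start. Second, the walk with these stretches cut out has its maximum in direction $u$ at time $i_0$. Cyclic shifts of the steps in a stretch preserve its law and its displacement, and almost surely exactly one of the $j_r$ shifts satisfies the first condition. Exactly one $i_0$ satisfies the second. Cutting out $j$ steps changes $\P[G=g]$ by the factor $q^j$.
\end{proof}

Since $u$ is uniform on $\Sp$, we obtain $\E\mu_l^s=h(s)^l\sigma$. The coarea formula for $u\mapsto(\ip u{v_r})_{r\le l}$ also describes the law of $S^+$ given $u$:
\begin{itemize}
\item[($*$)] The components of the steps along $u$ are independent of the transverse components. The latter have the law of independent Gaussian vectors reweighted by $|\hat v_1\wedge\dots\wedge\hat v_l|$.
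\end{itemize}

We write $\varsigma(v_1,\ldots,v_l)$ for the least singular value of the matrix with these columns.

\begin{lemma}[Well-separated vertices]\label{lem:graph}
Let $K_0,\ldots,K_l$ be sets of points of the walk, of diameter at most $\eta$. Suppose that $\varsigma(x_1-x_0,\ldots,x_l-x_{l-1})\geq4\sqrt d\,\eta$ for some $x_r\in K_r$. Then the $l$-faces whose $r$-th vertex lies in $K_r$ for all $r$ give total mass at most $C\rho^{d-1-l}$ to any cap of radius $\rho$.
\end{lemma}
\begin{proof}
Their normals lie in the cone $E$ on which the support functions of $K_0,\ldots,K_l$ agree. The support function of $K_r-x_r$ is $\eta$-Lipschitz. Hence $|\ip{u-u'}{x_r-x_{r-1}}|\le2\eta|u-u'|$ for $u,u'\in E$. The projection of $u-u'$ onto the span of the vectors $x_r-x_{r-1}$ therefore has length at most $|u-u'|/2$. So $E$ lies in a homogeneous Lipschitz graph over a subspace of dimension $d-l$. Finally, the normal sets of distinct $l$-faces overlap in sets of zero $(d-1-l)$-dimensional measure.
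\end{proof}

\section{Moment bounds in small caps}\label{sec:moments}

\begin{lemma}[Survival]\label{lem:survival}
Let $(R_i)$ be a walk with standard Gaussian steps and let $V$ be a cap of radius $\rho\le1/4$. For $\omega\geq0$ let $A_g$ be the event that some $u\in V$ satisfies $\ip u{R_i}\le\omega$ for all $i\le g$. Then
$$
\E\big[(1+|R_g|/\sqrt g)\,\mathbf 1_{A_g}\big]\le Ce^{C\omega}g^{(\rho-1)/2},\qquad g\geq1.
$$
\end{lemma}
\begin{proof}
We may assume $g\geq d$. Let $K$ be the positive hull of $R_1,\ldots,R_g$, with conic intrinsic volumes $\upsilon_i(K)$. We use two known facts. The squared norm of the projection onto $K$ of a uniform unit vector is a mixture of the laws ${\rm Beta}(i/2,(d-i)/2)$ with weights $\upsilon_i(K)$; see~\cite{MT}. For $i<d$, the mean of $\upsilon_i(K)$ is the coefficient of $x^i$ in $\prod_{r\le g}\frac{x+2r-1}{2r}$; see~\cite{GK}.

If $\omega=0$, then on $A_g$ the projection of the center of $V$ onto $K$ has norm at most $\rho$. By rotational invariance,
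$$
\P[A_g]\le C\sum_{i<d}\rho^i\,\E\upsilon_i(K)\le C\prod_{r\le g}\frac{\rho+2r-1}{2r}\le Cg^{(\rho-1)/2}.
$$
For $\omega>0$, prepend $\lceil\omega\rceil$ steps $\xi$ with $\ip u\xi\le-1$ for all $u\in V$. This costs a factor $Ce^{C\omega}$.

To include the weight, put $g_i=\lfloor g2^{-i}\rfloor$ and $D_i=R_{g_i}-R_{g_{i+1}}$. Then $|R_g|$ is at most $C\sqrt g$ plus the sum of those $|D_i|$ that exceed $2^{-i/4}\sqrt g$. The $i$-th term of this sum has mean at most $C\sqrt g\exp(-c2^{i/2})$. It is independent of $A_{g_{i+1}}$, which contains $A_g$ and has probability at most $Ce^{C\omega}2^{i/2}g^{(\rho-1)/2}$. Sum over $i$.
\end{proof}

For $m\geq1$, cut the times $0,\ldots,G$ into consecutive \emph{$m$-blocks} of length $\lceil ne^{-m}\rceil$. A block is \emph{visible} from a cap $V$ if it contains a maximizer of $\ip u{S_i}$ for some $u\in V$. Let $\nu_m(V)$ be the number of visible blocks.

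\begin{lemma}[Visible blocks]\label{lem:blocks}
Let $V$ have radius $\rho\le1/4$, and let $n_m$ be the number of blocks. Choose $p$ blocks, and let $g_0,\ldots,g_p$ be the numbers of blocks before, between and after them. Given $G$, the probability that all $p$ are visible is at most
\begin{equation}\label{eq:multi}
\frac{C_p\,n_m^{p\rho}}{\sqrt{(1+g_0)(1+g_p)}}\prod_{r=1}^{p-1}\frac{\rho+(1+g_r)^{-1/2}}{1+g_r}.
\end{equation}
Consequently, $\|\nu_m(V)\|_p\le C_p(1+\rho m)^{d-1}$ for caps of any radius $\rho$.
\end{lemma}
\begin{proof}
Sample the walk at the block boundaries and rescale it to have standard Gaussian steps. Condition on the path over the chosen blocks. Its rescaled oscillations there are independent and have Gaussian tails. The stretches between the chosen blocks are independent of them and of each other. The two outer stretches are handled by Lemma~\ref{lem:survival}.

Consider an inner stretch with $g\geq3$ steps and displacement $\Delta$, between blocks with oscillations $\omega$ and $\omega'$. Its first third, and its last third read backwards, must satisfy the events of Lemma~\ref{lem:survival}. Moreover $|\ip e\Delta|\le\rho|\Delta|+\omega+\omega'$, where $e$ is the center of $V$. Hence $|\ip e\Delta|\le2(\rho|\Delta_\perp|+\omega+\omega')$, where $\Delta_\perp$ is the part of $\Delta$ orthogonal to $e$. The $e$-component of the middle third is independent of everything else and has density at most $Cg^{-1/2}$. By Lemma~\ref{lem:survival}, the stretch contributes at most $Ce^{C(\omega+\omega')}g^{\rho-1}(\rho+g^{-1/2})$. Integrating over the oscillations gives~\eqref{eq:multi}.

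The sum of $((1+g_0)(1+g_p))^{-1/2}$ with $g_0+g_p$ fixed is bounded, and $n_m\le Te^m+1$. So all factorial moments of $\nu_m(V)$ are bounded when $\rho\le1/(4m)$. A larger cap is covered by $C(1+\rho m)^{d-1}$ such caps.
\end{proof}

\begin{proposition}[Moments]\label{prop:moments}
For $p\geq1$, $1\le s\le t$ and every cap $V$ of radius $1/s$,
$$
\|\mu_l^s(V)\|_p\le C_p\,s^{l+1-d}.
$$
The same holds for the walk with exactly $n$ steps.
\end{proposition}
\begin{proof}
Let $\Xi$ be the $\frac13$-H\"older constant of $B$ on $[0,T+1]$. It has bounded moments, and the image of an $m$-block has diameter at most $\Xi e^{-m/3}$. Call a face \emph{$m$-resolved} if its sides satisfy $\varsigma\geq4\sqrt d\,\Xi e^{-m/3}$. By Lemma~\ref{lem:graph}, the $m$-resolved faces give $V$ mass at most $Cs^{l+1-d}\nu_m(V)^{l+1}$. For $m_0=\lceil10s\rceil$ this has the required moments, by Lemma~\ref{lem:blocks}.

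For $m\geq m_0$, let $Y_m$ be the part of $\mu_l^s(V)$ coming from faces that are $(m+1)$-resolved but not $m$-resolved. The same bound gives $\|Y_m\|_{2p}\le C_pm^C$. The event $\Xi>e^{m/12}$ has probability at most $Ce^{-cm}$. Outside it, every face counted in $Y_m$ satisfies $\varsigma(\hat v_1,\ldots,\hat v_l)\le Ce^{s/2-m/4}\le Ce^{-m/5}$. In Lemma~\ref{lem:insert} the $\hat v_r$ are independent standard Gaussian vectors, so such faces have expected mass at most $Cs^le^{-m/5}$. Thus $\E Y_m\le Ce^{-cm}$. Interpolation gives $\|Y_m\|_p\le C_pe^{-c_pm}$, and we sum over $m\geq m_0$.
\end{proof}

\section{Conditioning on a skeleton}\label{sec:skeleton}

Attach independent uniform labels in $[0,1]$ to the steps. For $1\le s\le t$, a step is \emph{$s$-marked} if its label is at most $e^s/n$. The \emph{skeleton} is the sequence of positions reached by the marked steps, together with their labels but \emph{without} their times. It generates a $\sigma$-field $\F_s$, increasing in $s$. The marks cut the walk into \emph{segments}. Since $G$ is geometric, the segments are conditionally independent given $\F_s$.

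\subsection{Conditional means}
Fix $k$. Let $w=w(v_1,\ldots,v_{d-1})$ be the sum of the internal angles at the $k$-faces of the simplex with vertices $0,v_1,v_1+v_2,\ldots,v_1+\dots+v_{d-1}$.

Let $\bj\in\N^{d-1}$ and $I\subset\{1,\ldots,d-1\}$. Carry out the construction of Lemma~\ref{lem:insert} with $l=d-1$, but insert only the excursions with index in $I$. Denote the expectation by $\E_{\bj,I}$. Define the random measure
$$
\chi_{\bj,I}(\dd u):=\prod_{r\notin I}\frac{q^{j_r}}{j_r}\sum_{F\text{ with gaps }(j_r)_{r\in I}}\E_{\bj,I}\big[w\,\big|\,u,\ (v_r)_{r\in I}=\text{sides of }F\big]\,\gamma_F(\dd u).
$$
By ($*$), the conditional expectation does not depend on $(j_r)_{r\in I}$. Given $(v_r)_{r\in I}$, the vector $u$ is uniform on the unit sphere of their orthogonal complement. Lemma~\ref{lem:insert} therefore gives
\begin{equation}\label{eq:chi}
\E\int\Phi(u,S)\,\chi_{\bj,I}(\dd u)=\pi_\bj\,\E_{\bj,I}[w\,\Phi(u,S^+)].
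\end{equation}

\begin{lemma}[Short excursions are invisible in the skeleton]\label{lem:mean}
\hfill
\begin{itemize}
\item[(a)] If $I'\subset I$ and $j_r\le j$ for $r\in I\setminus I'$, then for every Borel set $A\subset\Sp$,
$$
\big\|\E[\chi_{\bj,I}(A)-\chi_{\bj,I'}(A)\,|\,\F_s]\big\|_1\le C\pi_\bj(je^s/n)^{1/2}.
$$
\item[(b)] Fix a plane $L$ and a function $\phi$ with $|\phi|\le1$. Let $Y=\sum\phi(u,v)$, summed over the edges with gap $j$ of the projection onto $L$, where $u\in L$ is the outer normal and $v\in\R^d$ is the side. Then $\|\E[Y|\F_s]-\E Y\|_1\le Cj^{-1}(je^s/n)^{1/2}$.
\end{itemize}
\end{lemma}
\begin{proof}
For (a), it suffices to treat $I\setminus I'=\{r\}$. By~\eqref{eq:chi} we must compare $\E_{\bj,I}[w\psi]$ with $\E_{\bj,I'}[w\psi]$, where $\psi$ is a function of $u$ and the skeleton with $|\psi|\le1$. Condition on $u$, on all components along $u$, and on the labels. By ($*$), we may regard the transverse steps as independent Gaussian vectors if we replace $w$ by a constant multiple of $\Phi:=w\,|\det(\hat v_1,\ldots,\hat v_{d-1})|$.

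The function $\Phi$ is locally Lipschitz in the matrix $\hat v$, with a constant of polynomial growth that does not depend on $\bj$. Indeed, the linear map $Q=\hat v'\hat v^{-1}$ takes one simplex to the other and changes each angle by at most $C\|Q-{\rm Id}\|$. Also $\|Q-{\rm Id}\|\,|\det\hat v|\le\|\hat v'-\hat v\|\,\|\hat v\|^{d-2}$.

Except with probability $je^s/n$, the $r$-th excursion carries no mark. If no mark follows it either, it does not affect the skeleton. Otherwise let $\ell$ be the number of steps from its end to the next mark, and subtract $v_r/\ell$ from each of these steps. As $v_r\perp u$, this changes only transverse components. After this modification, the skeleton with the excursion equals the unmodified skeleton without it.

Given $v_r$, the modification changes the Gaussian law by at most $|\hat v_r|\sqrt{j/\ell}$ in Hellinger distance. It changes each other $\hat v_{r'}$ by at most the same amount. So the two conditional expectations differ by at most $C\min(1,\sqrt{j/\ell})$. The labels are independent of the path, so $\ell$ is geometric with parameter $e^s/n$, and averaging gives $C(je^s/n)^{1/2}$.

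For (b), apply Lemma~\ref{lem:insert} to the projected walk, carrying the remaining coordinates along. Condition on $u$ and $v$ and make the same modification. No reweighting is needed in this case.
\end{proof}

\subsection{Decorrelation}
Call a random signed measure $X$ on $\Sp$ \emph{$s$-local} if its restriction to any cap is a function of the faces having normals in that cap, through their measures $\gamma_F$ on the cap, their sides, and their gaps truncated at $\lceil ne^{-s}\rceil$. The measures $\mu_l^{s'}$ with $s'\geq s$ are examples. Put $X^\circ:=X-\E[X|\F_s]$.

\begin{lemma}[Decorrelation]\label{lem:decor}
Let $X$ be $s$-local. Let $A,A'$ be Borel subsets of caps $V,V'$ of radius $1/s$ whose centers form an angle $\theta$.
\begin{itemize}
\item[(a)] Each such cap has an $\F_s$-measurable set of \emph{active} segments, and the probability that $V$ and $V'$ share an active segment is at most $Ce^{-c\theta s}$. The conditional expectation $X^*(A)$ of $X^\circ(A)$, given $\F_s$ and the segments active for $V$, satisfies $\|X^\circ(A)-X^*(A)\|_2\le Ce^{-cs}\|X^\circ(A)\|_4$.
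\item[(b)] We have $\|\E[X^\circ(A)X^\circ(A')|\F_s]\|_1\le Ce^{-c\theta s}\|X^\circ(A)\|_4\|X^\circ(A')\|_4$, and
$$
\|X^\circ(\Sp)\|_2\le Cs^{(d-1)/2}\sup_V\|X^\circ(V)\|_4 .
$$
\end{itemize}
\end{lemma}
\begin{proof}
Put $\kappa=e^{-s/4}$. Let $\mathcal G$ be the event that $B$ oscillates by at most $\kappa$ on every segment and on every subinterval of $[0,T]$ of length $e^{-s}$. Then $\P[\mathcal G^c]\le Ce^{-cs}$. Call a segment active for $V$ if, for some $u\in V$, its starting point comes within $2\kappa$ of the maximum of $\ip u\cdot$ over the starting points of all segments.

On $\mathcal G$, all maximizers for directions in $V$ lie in active segments. So do all times inside a gap shorter than $ne^{-s}$ between two such maximizers. Hence on $\mathcal G$ the variable $X^\circ(A)$ is determined by $\F_s$ and the active segments. Resample the other segments. The value is unchanged if both configurations belong to $\mathcal G$, so H\"older's inequality gives the bound on $X^\circ-X^*$.

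To estimate the probability of sharing, we may assume $\theta\geq C/s$. Let $D\subset\R^d$ be open, of standard Gaussian measure at most $\frac12-x$, where $x\geq0$. Then
\begin{equation}\label{eq:OU}
\P\big[B(\tau)\in\sqrt\tau\,D\text{ for all }\tau\in[g_0,g]\big]\le(g_0/g)^{1/2+cx}.
\end{equation}
Indeed, $e^{-r/2}B(e^r)$ is a stationary Ornstein--Uhlenbeck process. So the left side is at most $(g_0/g)^{\lambda_1(D)}$, where $\lambda_1(D)$ is the bottom of the Dirichlet spectrum of $-\frac12(\Delta-y\cdot\nabla)$ in $D$. Among sets of given Gaussian measure, half-spaces minimize $\lambda_1$; see~\cite{Eh}. For $\{y_1>z\}$, the eigenvalue equals $\frac12$ at $z=0$ and increases in $z$ with positive derivative. This proves~\eqref{eq:OU}.

Let $D^\omega$ be the set of $y$ with $\min_{u\in V}\ip uy<\omega$ and $\min_{u\in V'}\ip uy<\omega$. The cone $D^0$ has Gaussian measure at most $\frac12-\frac\theta{2\pi}+\frac Cs$. We claim that for $\omega\geq1$,
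\begin{equation}\label{eq:wedge}
\P[B(\tau)\in D^\omega\text{ for all }\tau\le g]\le C\omega^2g^{-1/2-c\theta},
\end{equation}
where $c$ is so small that $c\theta\le1/4$. If $\theta>1$, apply~\eqref{eq:OU} to $D^\eps$ with a small fixed $\eps$ and $g_0=(\omega/\eps)^2$. If $\theta\le1$, prepend a piece of path of duration $\omega^2$. With probability at least $c$, its displacement has scalar product at most $-\omega$ with every $u\in V\cup V'$. Then apply~\eqref{eq:OU} to $D^0$ with $g_0=\omega^2$.

Cut $[0,T]$ into $J$ intervals of length $\kappa^2$, the last one possibly shorter. Suppose that $\mathcal G$ occurs and that a shared segment starts in the $i$-th interval. Rescale space by $\kappa$ and time by $\kappa^2$. The two paths running away from this interval then stay in $D^\omega$, where $\omega$ is $4$ plus the rescaled oscillation on the interval. By~\eqref{eq:wedge} and independence, the total probability is at most
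$$
C\sum_{i\le J}\big(i(J+1-i)\big)^{-1/2-c\theta}\le CJ^{-c\theta}.
$$
Since $J\geq e^{s/4}$ except with probability $Ce^{-s/4}$, this proves (a).

If no segment is shared, $X^*(A)$ and $X^*(A')$ are conditionally independent and centered. H\"older's inequality gives the first bound in (b). For the second, write $X^\circ(\Sp)=\sigma(V)^{-1}\int X^\circ(V_u)\,\sigma(\dd u)$, where $V_u$ is the cap with center $u$, and integrate the first bound.
\end{proof}

For $a\le a'$ define the centered measure of the edges with level in $(a,a']$ by
$$
Z[a,a']:=\mu_1^{a'}-\mu_1^a-(h(a')-h(a))\,\sigma .
$$

\begin{corollary}[One band of levels]\label{cor:band}
Let $1\le s\le a\le a'\le\min(2a,t)$. For every Borel set $A$,
$$
\big\|\E[Z[a,a'](A)|\F_s]\big\|_2\le Ca\,e^{-c(a-s)},\qquad
\|Z[a,a'](\Sp)\|_2\le Ca^{(3-d)/2}\Big(\frac{a'-a+1}a\Big)^{c}.
$$
\end{corollary}
\begin{proof}
By Lemma~\ref{lem:mean}(b) and~\eqref{eq:crofton}, the conditional mean has $L^1$-norm at most $Ce^{-(a-s)/2}$. By Proposition~\ref{prop:moments} its $L^4$-norm is at most $Ca$. Interpolation gives the first bound.

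For the second we may assume $a\geq2$. On a cap of radius $2/a$, the measure $Z[a,a']$ has $L^1$-norm at most $C(a'-a+1)a^{1-d}$ and $L^8$-norm at most $Ca^{2-d}$. Interpolate, apply Lemma~\ref{lem:decor}(b) with $s=a/2$, and add the first bound.
\end{proof}

\subsection{Return to a deterministic number of steps}
\begin{lemma}\label{lem:derandom}
Let $E_\eps=\{n\le G\le(1+\eps)n\}$. Then $\lim_{\eps\downarrow0}\limsup_n\P[\mathsf C\ne C_{n,d}\,|\,E_\eps]=0$. If $s\to\infty$, then $E_\eps$ differs from an event in $\F_s$ by a set of probability $o(1)$.
\end{lemma}
\begin{proof}
By Blumenthal's zero-one law for the reversed path, $B(1)$ lies almost surely in the interior of $\conv B([0,1])$. This gives the first claim. The number of marks divided by $e^s$ approximates $T$, which gives the second.
\end{proof}

Since $\liminf_n\P[E_\eps]>0$, errors that vanish in probability for $\mathsf C$ also vanish for $C_{n,d}$. Likewise, a limit law for $\mathsf C$ that holds conditionally on $\F_s$, for some $s\to\infty$, also holds for $C_{n,d}$.

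\section{Reduction to the edges}\label{sec:reduction}

Let $s_b=2^b$ for $0\le b<b^*$ and $s_{b^*}=t$, where $b^*=\lceil\log_2t\rceil$. Put $Z_b:=Z[s_{b-1},s_b]$ for $b\geq1$ and $Z_0:=\mu_1^{s_0}-h(s_0)\sigma$. Then
\begin{equation}\label{eq:W}
W=\sum_{b\le b^*}Z_b(\Sp),\qquad\|Z_b(\Sp)\|_2\le Cs_b^{(3-d)/2}.
\end{equation}
This estimate already shows the three regimes: the sum is dominated by its last terms if $d=2$, and by its first terms if $d\geq4$.

\begin{proposition}[Reduction]\label{prop:reduction}
We have
$$
f_k(\mathsf C)=c_{k,d}\big(t^{d-1}+(d-1)t^{d-2}W\big)+R,
$$
where $\E|R|$ is $O(1)$ for $d=2$, $O(t)$ for $d=3$, and $O(t^{d-5/2})$ for $d\geq4$.
\end{proposition}
\begin{proof}
We ignore the event $G<d$, which has probability $O(1/n)$. For $d=2$ we have $f_0=f_1=2\mu_1^t(\Sp)$, so let $d\geq3$.

The odd conic intrinsic volumes of the normal cone of a $k$-face $F$ add up to $\frac12$. The $i$-th of them is the sum, over the $(d-i)$-faces $F'\supset F$, of the external angle at $F'$ times the internal angle of $F'$ at $F$; see~\cite[Section~6.5]{SW}. Sum over $F$. The terms with $i\geq3$ are bounded by $C\sum_{l\le d-3}\mu_l^t(\Sp)$, which has mean $O(t^{d-3})$. Hence, up to this error, $f_k(\mathsf C)$ equals the sum of $w$ over the facets.

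The average of $w(v_1,\ldots,v_{d-1})$ over all orderings of its arguments is the constant $\bar w=c_{k,d}/2$. Indeed, the lattice translates of the $(d-1)!$ simplices form the Freudenthal triangulation of $\R^{d-1}$. The angles around each of its $k$-faces add up to $1$, and there are $k!\stirlingsec d{k+1}$ translation classes of $k$-faces.

Let $I_b(\bj)$ be the set of indices $r$ for which $j_r$ has level at most $s_b$, and let $I_{-1}(\bj)=\emptyset$. Put $U_b=\sum_\bj\chi_{\bj,I_b(\bj)}$. Then $U_{-1}=\bar w\,t^{d-1}\sigma$, while $2U_{b^*}(\Sp)$ is the sum of $w$ over the facets.

Split the sum defining $U_b-U_{b-1}$ according to $|I_b(\bj)|$. The terms with $|I_b|=0$ vanish. In the terms with $|I_b|=1$, we sum over the position of the one long gap and over all values of the short ones. This symmetrizes $w$, and so
$$
U_b-U_{b-1}=\bar w\,(d-1)(t-h(s_b))^{d-2}Z_b+X_b,
$$
where $X_b$ collects the terms with $|I_b|\geq2$.

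Write $s=s_b$. A term with $|I_b|=l\geq2$ has $d-1-l$ gaps of level above $s$, and $t^{d-1-l}\le t^{d-3}s^{2-l}$. Therefore the variation measure of $X_b$ satisfies
$$
|X_b|\le Ct^{d-3}\sum_{l=0}^{d-1}s^{2-l}\mu_l^s .
$$
By Proposition~\ref{prop:moments}, its mass on a cap of radius $4/s$ has $L^4$-norm at most $Ct^{d-3}s^{3-d}$. For $b\geq2$, the measure $X_b$ is $(s_{b-1}/2)$-local. By Lemma~\ref{lem:mean}(a) and interpolation, its conditional mean given $\F_{s_{b-1}/2}$ has $L^2$-norm at most $Ct^{d-3}e^{-cs}$. Lemma~\ref{lem:decor}(b) now gives
$$
\|X_b(\Sp)\|_2\le Ct^{d-3}s_b^{(5-d)/2}.
$$
For $b\le1$ this follows from Proposition~\ref{prop:moments} alone. By~\eqref{eq:W}, replacing $(t-h(s_b))^{d-2}$ by $t^{d-2}$ causes an error of the same size. Summing over $b$ completes the proof.
\end{proof}

\section{The local limit theorem}\label{sec:local}

Fix $K,\eps_0>0$, and let $n,a\to\infty$ with $Ka\le(1-\eps_0)t$. We work in a cap $V$ with center $e$ and radius $\rho=O(1/a)$, and identify $u\in V$ with the projection of $a(u-e)$ onto $e^\perp$. For an arc $\alpha\subset V$ of a great circle, let $N^s(\alpha)$ be the corresponding edge count $N_L^s(\alpha)$. It has bounded moments for $s\le Ka$, by Proposition~\ref{prop:moments} in the plane.

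\subsection{Clusters}
Let $\mathcal T$ be the set of times $i/n$ at which $\ip u{S_i}$ is maximal for some $u\in V$. A \emph{hole} is an interval between consecutive points of $\mathcal T$. Its level is the positive part of $\log(1/\text{length})$. Cutting $\mathcal T$ at the holes of level at most $s$ produces the \emph{$s$-clusters}.

Let $Y$ be the number of holes with level in an interval $J\subset[0,(1+\eps_0/2)Ka]$. Apply~\eqref{eq:multi} with $m=(1+\eps_0)Ka$ and $p=2,3,4$. This yields
\begin{equation}\label{eq:holes}
\E Y\le C\varrho,\qquad\E\,Y(Y-1)\le C\varrho^2,\qquad\text{where }\varrho=\rho(|J|+1)+e^{-ca}.
\end{equation}

Fix finitely many points $u_i\in V$ and the arcs between them. Let $s\le Ka$ be a fixed positive multiple of $a$, and put $\eta=\exp(-a^{3/4}/4)$. The following hold with probability tending to one.
\begin{itemize}
\item[(R1)] Distinct $s$-clusters are at least $e^{-s}\eta^{-4}$ apart in time. Each has time diameter at most $e^{-s}\eta^2$, and its image has diameter at most $e^{-s/2}$.
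\item[(R2)] Each edge on one of the arcs that joins distinct $s$-clusters has projected length at least $e^{-s/2}/\eta$. Its side $v$ satisfies $|\ip{u_i}v|>2\eta|v|$ for all $i$.
\end{itemize}
For (R1), note that by~\eqref{eq:holes} there is no hole with level within $a^{3/4}$ of $s$, and by Lemma~\ref{lem:blocks} we have $\nu_{s+a^{3/4}}(V)\le a$. Then use L\'evy's modulus of continuity. For (R2), Lemma~\ref{lem:insert} bounds the expected number of offending edges with gap at least $ne^{-s}\eta^{-4}$ by $Ca\eta$.

On this event we have three consequences.
\begin{itemize}
\item[(C1)] An edge on one of the arcs has level at most $s$ exactly when it joins distinct $s$-clusters.
\item[(C2)] As $u$ moves along one of the arcs, the maximizer never returns to an $s$-cluster it has left.
\item[(C3)] Suppose that an edge with side $v$, on one of the arcs, joins two $s$-clusters, and that the maximizer for $u_i$ lies in one of them. Then the sign of $\ip{u_i}v$ tells in which.
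\end{itemize}
Here (C1) and (C3) are immediate. For (C2), suppose the cluster is left through an edge of projected length $\ell$. After a further rotation by an angle $\varphi$, the new vertex exceeds the whole cluster by at least $\ell\sin\varphi-e^{-s/2}\varphi>0$.

\subsection{Convergence}
\begin{proposition}[Conditional local limit]\label{prop:local}
Suppose that the rescaled points $u_1,\ldots,u_r$ converge to distinct points. For $0<x\le K$ let $\mathcal P_x$ be the partition of $\{1,\ldots,r\}$ by the $xa$-clusters of their maximizers. Let $a_0=o(a)$.

Conditionally on $\F_{a_0}$, the joint finite-dimensional laws of $\mathcal P_x$ and of the counts $N^{xa}(\alpha)$, for the arcs between the points, converge in probability. The limits are the laws of the partitions by $\mathcal Y_x$ and of the numbers of its walls crossing the limiting segments. Moreover, with probability tending to one, $N^{xa}(\alpha)$ equals an $\F_{xa}$-measurable variable.
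\end{proposition}
\begin{proof}
\emph{Step 1: measurability.} Let $s=xa$. With probability tending to one, $B$ oscillates by at most $ae^{-s/2}$ on each segment. So the skeleton maximizer for $u_i$ comes within $ae^{-s/2}$ of the maximum of $\ip{u_i}B$, and so does the maximizer of the walk. Seen from its maximum, a one-dimensional Brownian motion consists of two Brownian meanders~\cite{De}, which are locally three-dimensional Bessel processes. Hence, with probability tending to one, both times lie within $a^3e^{-s}$ of the Brownian maximizer.

By (R1), two points then belong to the same block of $\mathcal P_x$ exactly when at most $a^4$ marks lie between their skeleton maximizers, again with probability tending to one. Thus $\mathcal P_x$ equals an $\F_{xa}$-measurable partition with probability tending to one.

\emph{Step 2: transitions.} Let $s=xa$ and $s'=(x+\eps)a$. By~\eqref{eq:holes}, at most one hole has level in $(s,s']$, except with probability $O(\eps^2)+o(1)$. In that case at most one block splits, and it splits in two.

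Let $Q=Q_+\sqcup Q_-$ be a set of our points, and choose $u\in Q_+$ and $u'\in Q_-$. Let $Y$ count the edges on the arc $[u,u']$ that have level in $(s,s']$ and for which $v^\perp$ separates $Q_+$ from $Q_-$. Suppose that $Q$ is a block of $\mathcal P_x$ and that the events above occur at both levels. By (C2) the arc stays in one $s$-cluster. By (C1)--(C3), we have $Y=1$ if $Q$ splits into $Q_+$ and $Q_-$, and $Y=0$ otherwise. Since $\|Y\|_4\le C$, the exceptional event contributes $O(\eps^{3/2})+o(1)$ to the mean of $Y$.

By Lemma~\ref{lem:insert}, $\E Y$ is $h(s')-h(s)$ times the probability that a uniformly random linear hyperplane separates $Q_+$ from $Q_-$. For two points at angle $\theta$ that probability is $\theta/\pi$. In general,
$$
\E Y\to\eps\,\Lambda(\text{hyperplanes separating }Q_+\text{ from }Q_-).
$$
Edges with level in $(s,s+a^{3/4}]$ contribute $o(1)$ to this mean. For the others, Lemma~\ref{lem:mean}(b) applies, and so $\E[Y|\F_s]-\E Y\to0$ in $L^1$.

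Therefore the law of $\mathcal P_{x+\eps}$ given $\F_{xa}$ agrees with the STIT transition from $\mathcal P_x$, up to $O(\eps^{3/2})+o(1)$ in $L^1$. The partition $\mathcal P_\eps$ is trivial except with probability $O(\eps)+o(1)$, by~\eqref{eq:holes}. Iterate over $O(1/\eps)$ steps, using Step 1, and let $\eps\downarrow0$. This proves the claim for the partitions.

\emph{Step 3: counts.} Divide an arc $\alpha$ into $m$ equal parts and add the division points to the $u_i$. By (C1) and (C2), $N^{xa}(\alpha)$ is the number of parts whose endpoints lie in different blocks of $\mathcal P_x$, unless some part meets three clusters. By~\eqref{eq:holes}, applied to caps of radius $O(1/(ma))$, the latter has probability $O(1/m)+o(1)$. Letting $m\to\infty$ gives both claims about the counts.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fan}]
Take $a=t$ and $K=1-\eps$. Directions in different blocks of $\mathcal P_{1-\eps}$ have different maximizers. By (C1) and (C2), directions in the same block have the same maximizer unless the arc between them carries an edge of level above $(1-\eps)t$. The expected number of such edges is $O(\eps)$. Apply Proposition~\ref{prop:local}, let $\eps\downarrow0$, and use Lemma~\ref{lem:derandom}.
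\end{proof}

\section{Central limit theorems in dimensions two and three}\label{sec:clt}

\begin{proposition}[Central limit theorem for one band]\label{prop:bandclt}
Let $d\in\{2,3\}$. Fix $K>1$ and $\eps_0>0$, and let $a\to\infty$ with $Ka\le(1-\eps_0)t$ and $a_0=o(a)$. Put $\hat Z=a^{(d-3)/2}Z[a,Ka](\Sp)$. Then $\E[\hat Z^2|\F_{a_0}]\to\varkappa$ in $L^1$, and the conditional law of $\hat Z$ given $\F_{a_0}$ converges in probability to ${\rm N}(0,\varkappa)$. Here $\varkappa=(K-1)/2$ for $d=2$ and $\varkappa=\log K$ for $d=3$.
\end{proposition}
\begin{proof}
By the tower property we may assume $a_0\geq a/\log a$. Write $Z=Z[a,Ka]$, and express $Z(\Sp)$ as an average over caps of radius $1/a$.

For two such caps at angle $\theta$, the $L^1$-norm of $a^{2(d-2)}\E[Z(V)Z(V')|\F_{a_0}]$ is at most $Ce^{-c\theta a}$. This follows from Lemma~\ref{lem:decor}(b) at level $a/2$, Proposition~\ref{prop:moments} and Corollary~\ref{cor:band}. If $\theta a$ converges, then the same quantity converges in $L^1$ to the corresponding covariance for the STIT process. This follows from~\eqref{eq:crofton}, Proposition~\ref{prop:local} and the bounded moments of the counts. By dominated convergence, the limit of $\E[\hat Z^2|\F_{a_0}]$ is determined by the variance per unit volume of the walls of $\mathcal Y$ born during $(1,K]$.

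For $d=2$ these walls form a Poisson process of intensity $(K-1)/\pi$. The rescaled circle has length $2\pi a$, and each edge has mass $\frac12$. Hence $\varkappa=(K-1)/2$.

For $d=3$, lines with law $\Lambda$ have length $\frac12$ per unit area. The centered wall length in a bounded set is a martingale in the time parameter $x$, and its jumps are the lengths of the new chords in that set; compare~\cite{ST}. Two points at distance $y$ lie in the same cell of $\mathcal Y_x$ with probability $e^{-xy/\pi}$. The variance per unit area is therefore
$$
\int_1^K\frac12\int_\R e^{-x|y|/\pi}\,\dd y\,\dd x=\pi\log K.
$$
The rescaled sphere has area $4\pi a^2$, and $\mu_1$ is the rescaled length divided by $2\pi a$. Hence $\varkappa=\log K$.

For normality, partition $\Sp$ into $O(a^{d-1})$ sets $A$ of diameter at most $1/a$. Apply Lemma~\ref{lem:decor}(a) at level $a_0$. Together with Corollary~\ref{cor:band}, it shows that $\hat Z$ may be replaced by $\sum_AY_A$, where $Y_A=a^{(d-3)/2}Z^*(A)$. With probability tending to one, sets at distance more than $(\log a)^2/a_0$ share no active segment. Given $\F_{a_0}$, the centered variables $Y_A$ then have a dependency graph of degree $D\le C(\log a)^6$. Also $\|Y_A\|_4\le Ca^{(1-d)/2}$.

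By Stein's method~\cite[Theorem~3.6]{Ro}, a sum with such a dependency graph and with variance bounded below is within Wasserstein distance
$$
CD^2\sum_A\E|Y_A|^3+CD^{3/2}\Big(\sum_A\E Y_A^4\Big)^{1/2}
$$
of the normal law with the same variance. With conditional moments in place of moments, this bound tends to zero in probability.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
Write $W=W^{\eps t}+Z[\eps t,(1-\eps)t](\Sp)+Z[(1-\eps)t,t](\Sp)$. By Corollary~\ref{cor:band}, the first and last terms have $L^2$-norm at most $C\eps^c\sqrt t$ for large $n$. By Proposition~\ref{prop:bandclt}, the middle term is conditionally asymptotically normal with variance $(1-2\eps)t/2$. Let $\eps\downarrow0$, and apply Proposition~\ref{prop:reduction} and Lemma~\ref{lem:derandom}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
We first show that
\begin{equation}\label{eq:doob}
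\|\E[W|\F_s]-W^s\|_2\to0\qquad\text{as }s\to\infty,\ s\le t/2 .
\end{equation}
Let $V$ be a cap of radius $1/s$. By~\eqref{eq:crofton} and the last assertion of Proposition~\ref{prop:local}, we have $\|\mu_1^s(V)-\E[\mu_1^s(V)|\F_s]\|_4=o(1/s)$. Lemma~\ref{lem:decor}(b) then gives $\|W^s-\E[W^s|\F_s]\|_2\to0$. Now split $W-W^s$ at level $(1+\eps)s$. By Corollary~\ref{cor:band}, the first part has norm at most $C\eps^c+o(1)$. The conditional mean of the second part tends to zero, by the same corollary applied to dyadic bands. This proves~\eqref{eq:doob}.

Let $b_0=\lceil\log b^*\rceil$. For $b_0<b\le b^*-2$ define the martingale differences
$$
\Delta_b=\E[W|\F_{s_b}]-\E[W|\F_{s_{b-1}}].
$$
By~\eqref{eq:W} and~\eqref{eq:doob}, we have $\|W-\sum_b\Delta_b\|_2=O(b_0)$, and $\|\Delta_b-Z_b(\Sp)\|_2\to0$ uniformly in $b$.

Apply Proposition~\ref{prop:bandclt} with $K=2$. Convergence in law together with convergence of second moments shows that the $\Delta_b^2$ are uniformly integrable. The proposition also gives
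$$
\lim_{r\to\infty}\limsup_{n\to\infty}\max_b\big\|\E[\Delta_b^2|\F_{s_{b-r}}]-\log2\big\|_1=0 .
$$
For fixed $r$, the array $\Delta_b^2-\E[\Delta_b^2|\F_{s_{b-r}}]$ is a sum of $r$ uniformly integrable martingale difference arrays. Its average over $b$ thus tends to zero in $L^1$, as in~\cite{An}. Hence
$$
\frac1{b^*}\sum_b\Delta_b^2\to\log2\quad\text{in }L^1,\qquad\frac1{b^*}\,\E\max_b\Delta_b^2\to0 .
$$
These are the hypotheses of the martingale central limit theorem~\cite[Theorem~3.2]{HH}. They remain valid after conditioning on any events in $\F_{s_{b_0}}$ whose probabilities are bounded below. Since $b^*\log2\sim\log t$, we obtain $W/\sqrt{\log t}\to{\rm N}(0,1)$ under every such conditioning. Proposition~\ref{prop:reduction} and Lemma~\ref{lem:derandom} complete the proof.
\end{proof}

\section{The non-Gaussian limit in dimensions four and higher}\label{sec:high}

Let $d\geq4$. From now on $W_n^s$ and $W_n$ denote $W^s$ and $W$ computed for $C_{n,d}$ instead of $\mathsf C$.

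\subsection{Convergence}
By Corollary~\ref{cor:band}, we have $\|W-W^s\|_2\le Cs^{-1/2}$ and $\|W\|_2\le C$. By Lemma~\ref{lem:derandom}, $W_n-W_n^s\to0$ in probability as first $n\to\infty$ and then $s\to\infty$. By Proposition~\ref{prop:reduction}, $\Theta_{n,k}-W_n\to0$ in probability. It remains to find the limit of $W_n^s$ for fixed $s$.

Consider a planar Brownian motion and its images $K_1,K_2,K_3$ of three disjoint closed intervals with rational endpoints. Given the increments inside the intervals, the translations of $K_2$ and $K_3$ relative to $K_1$ have a joint density on $\R^4$. The translations for which the three support functions agree in some direction form a locally Lipschitz image of a three-dimensional set. The translations for which $K_1$ and $K_2$ have a common maximizing point in some direction lie on countably many rectifiable curves in $\R^2$. Both sets are null. So, almost surely, every direction has at most two maximizing times, and two such times give distinct points.

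Near a direction with two maximizing times, the maximizers of the walk lie in small neighborhoods of these times when $n$ is large. The two corresponding support functions cross, and by the argument of Lemma~\ref{lem:graph} they cross only once. So exactly one edge of the discrete hull joins the two neighborhoods. Near a direction with one maximizing time, all edges have gap less than $\eps n$ when $n$ is large.

By compactness, $N_L^s(\Sp)\to\mathsf N_\eps(L)$ almost surely for $\eps=e^{-s}$, provided $\eps$ avoids a countable set. Proposition~\ref{prop:moments} gives convergence in $L^1$, and~\eqref{eq:crofton} yields $\mu_1^s(\Sp)\to\Gamma_\eps$. Moreover
$$
h(s)\to\int_\eps^\infty\frac{e^{-x}}x\,\dd x=\log(1/\eps)-\gamma_{\rm E}+O(\eps).
$$
It follows that $\Gamma_\eps-\log(1/\eps)$ is Cauchy in probability and that $W_n\to M_d$. Monotonicity of $\Gamma_\eps$ removes the restriction on $\eps$.

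Restricting the bound $\|W\|_2\le C$ to the event $n\le G\le2n$ shows that $\E W_g^2\le C$ for some $g\in[n,2n]$. So $W_n$ is bounded in $L^2$ along a subsequence. Therefore $\E M_d^2<\infty$, and $W_n\to M_d$ in $L^1$ along this subsequence.

\subsection{The lower tail}
We force the hull to have a corner near the starting point. This has polynomial cost and suppresses a logarithmic number of edges.

Let $\Psi$ be a bounded function of the interpolated path that is Lipschitz in the supremum norm. In Lemma~\ref{lem:insert} for $n$ steps and $l=1$, the direction $u$ is independent of the walk into which the excursion is inserted. Appending $j$ fresh steps to that walk, instead of inserting the excursion, changes the path by at most $C(j/n)^{1/3}$ in mean. Hence
\begin{equation}\label{eq:lip}
\Big|\E\Big[\Psi\sum_{F\text{ with gap }j}\gamma_F(A)\Big]-\frac{\sigma(A)}j\,\E\Psi\Big|\le\frac Cj\,{\rm Lip}(\Psi)\,(j/n)^{1/3}.
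\end{equation}

Let $\mathbb B$ be the unit ball, $e$ a unit vector and $\ell=40\sqrt d$. Let $\eta>0$ be small and let $3\sqrt\delta\le\eta$. Cut the path at the times $\delta$ and $\frac12$, rounded to multiples of $1/n$, into three independent pieces. Impose the following conditions.
\begin{itemize}
\item[(i)] Relative to its endpoint, the hull of the first piece lies between $2\sqrt\delta\,\mathbb B$ and $3\sqrt\delta\,\mathbb B$.
\item[(ii)] Relative to its start, the second piece stays in $\conv(\sqrt\delta\,\mathbb B\cup(\ell e+\mathbb B))$ and ends within $\eta$ of $\ell e$.
\item[(iii)] Relative to its start, the hull of the third piece lies between $(1+2\eta)\mathbb B$ and $(1+3\eta)\mathbb B$.
\end{itemize}

Choose functions $\psi_1,\psi_2,\psi_3$ of the respective pieces, with values in $[0,1]$, that vanish unless the respective condition holds. We take $\psi_1$ and $\psi_3$ to be fixed Lipschitz functions of the pieces in Brownian scaling, with positive means; they exist by the support theorem. We can take ${\rm Lip}(\psi_2)\le C_\eta\delta^{-1/2}$ and $\E\psi_2\geq c_\eta\delta^{C_1}$ for large $n$, with $C_1$ independent of $\eta$. Indeed, the second piece can be steered along the axis through $O(\log(1/\delta))$ dyadic scales at a constant cost per scale, and only the last scale involves $\eta$. Put $\Psi=\psi_1\psi_2\psi_3$ and $\eps=\delta^{3C_1+3}$.

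By~\eqref{eq:lip}, under the probability measure with density $\Psi/\E\Psi$, the edges with gap at most $\eps n$ have expected mass at most $\log(\eps n)+C_\eta$.

Now consider the longer edges. Where $\Psi>0$, the second piece lies in the interior of the hull. Edges joining the first piece to the third have mass at most $C$, by Lemma~\ref{lem:graph}. Edges within the first piece, respectively the third, are edges of the hull of that piece, and their normals lie in
$$
A_1=\{u:\ell\ip ue\le-1+\eta\},\qquad\text{respectively}\qquad A_3=\{u:\ell\ip ue\geq-1-4\eta\}.
$$
Apply~\eqref{eq:lip} to each of these pieces, after scaling and with its own weight. The expected masses are at most $\sigma(A_1)\log(\delta/\eps)+C_\eta$ and $\sigma(A_3)\log(1/\eps)+C_\eta$.

We have $\sigma(A_1)\geq c$ and $\sigma(A_1)+\sigma(A_3)\le1+C\eta$. Adding the four contributions and subtracting $\log n$, we get
$$
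\frac{\E[W_n\Psi]}{\E\Psi}\le-\big(c-C\eta(3C_1+3)\big)\log\frac1\delta+C_\eta .
$$
Fix $\eta$ so small that the bracket is at least $c/2$. Pass to the limit along the subsequence on which $W_n\to M_d$ in $L^1$. Jensen's inequality gives, for $z>0$,
$$
\E e^{-zM_d}\geq\E\Psi\cdot\exp\Big(-z\,\frac{\E[M_d\Psi]}{\E\Psi}\Big)\geq c_{\eta,z}\,\delta^{C_1-cz/2}.
$$
Letting $\delta\downarrow0$ shows that $\E e^{-zM_d}=\infty$ for $z>2C_1/c$. This completes the proof of Theorem~\ref{thm:main}(c). \hfill$\Box$

\end{document}
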